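\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Enc}{Enc}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bits}{\{0,1\}}
\newcommand{\up}{^{\uparrow}}

\begin{document}

\title{Lifting grid norms, and optimal explicit separations in multiparty communication complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kelley, Lovett, and Meka \cite{KLM24} gave an explicit function on $[N]^3$ whose randomized Number-on-Forehead (NOF) complexity is $O(1)$ and whose non-deterministic NOF complexity is $\Omega(\log^{1/3}N)$. Kelley and Lyu \cite{KL25} raised the lower bound to $\Omega(\log^{1/2}N)$.

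We give an explicit function with randomized complexity $O(1)$ and non-deterministic complexity $\Omega(\log N)$, which is optimal. The construction works for any number $k$ of players: the lower bound is $\Omega(\log(N)/2^k)$, and the randomized cost is an absolute constant independent of $k$. The proof uses no density increment. Algebraic geometry codes provide a fairly dense set of orthogonal pairs that two players can recognize at constant cost. We transfer this set to $k$ players by a lifting theorem, which bounds the correlation of a lifted matrix with any cylinder intersection by the $U(2,2)$ grid norm of the matrix.
\end{abstract}

\section{Introduction}

In the Number-on-Forehead (NOF) model of Chandra, Furst, and Lipton \cite{CFL83}, $k$ players evaluate a function on $[N]^k$, and player $i$ sees all inputs except the $i$-th. Beame, David, Pitassi, and Woelfel \cite{BDPW10} showed by a counting argument that randomness can give the largest possible saving here. Some functions cost $O(1)$ bits with public coins and $\Omega(\log N)$ bits without them, even non-deterministically. For explicit functions of constant randomized cost, they obtained a deterministic lower bound of $\Omega(\log\log N)$.

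Kelley, Lovett, and Meka \cite{KLM24} adapted the methods of \cite{KM23} to graphs and obtained an explicit separation of $O(1)$ versus $\Omega(\log^{1/3}N)$ for three players. Kelley and Lyu \cite{KL25} made the sifting step more efficient and proved $\Omega(\log^{1/2}N)$ for the same function. They also asked about four or more players. Yang and Zhang \cite{YZ25} obtained $O(1)$ versus $\Omega(\log(N)/2^k)$ for $k$ players, against \emph{one-way} deterministic protocols. For unrestricted protocols, the best explicit bounds we know of are $\Omega(\log^{1/2}N)$ for $k=3$ and $\Omega(\log\log N)$ for $k\ge4$.

We prove an explicit separation of $O(1)$ versus $\Omega(\log(N)/2^k)$ against unrestricted non-deterministic protocols. The usual obstacle to such a result is that the discrepancy method, the main source of NOF lower bounds, applies to randomized protocols as well. So our function cannot have small discrepancy. However, its $1$-inputs can form a fairly dense \emph{subset} of the $1$-inputs of another function that does have small discrepancy. This is enough for a non-deterministic lower bound, and it leaves room for a cheap randomized protocol.

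\paragraph{Cylinder Intersections.}
A \emph{cylinder intersection} on $\Omega=X_1\times\cdots\times X_k$ is a product $F=f_1\cdots f_k$ of functions $f_i:\Omega\to\bits$, where $f_i$ does not depend on the $i$-th coordinate. We identify sets with their indicator functions. Our structural result concerns the following way of turning a matrix into a function of $k$ inputs.

\begin{definition}[Lift]\label{def:lift}
Let $k\ge2$ and $1\le s\le n$. Let $\K=\F_{2^n}$, and let $\rho:\K\to\F_2^s$ return the first $s$ coordinates in a fixed basis of $\K$ over $\F_2$. The \emph{lift} of $w:\F_2^s\times\F_2^s\to\R$ is the function on $\K^k$ given by
$$
w\up(x,y,z_1,\dots,z_{k-2}):=w\big(\rho(x\cdot z_1\cdots z_{k-2}),\ \rho(y\cdot z_1\cdots z_{k-2})\big).
$$
\end{definition}

Player 2 knows the first argument of $w$, and player 1 knows the second. Hence any two-party protocol for a Boolean matrix $w$ is also a $k$-party protocol for $w\up$, at the same cost. In the other direction, we bound what all $k$ players can detect in terms of the grid norm of $w$, defined in \eqref{eq:grid}.

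\begin{theorem}[Lifting the Grid Norm]\label{thm:lift}
Suppose that $n\ge2^ks$. For every $w:\F_2^s\times\F_2^s\to[-1,1]$ and every cylinder intersection $F$ on $\K^k$,
$$
\big|\E[F\cdot w\up]\big|\le\|w\|_{U(2,2)}+2^{-s/2}.
$$
\end{theorem}

The right-hand side does not depend on $k$. The number of players enters only through the input length.

\paragraph{Optimal Explicit Separations.}
Lifting a suitable matrix gives our main result.

\begin{theorem}\label{thm:main}
For every $k\ge2$ and $n\ge2^{k+13}$, with $N=2^n$, there is a total function $D:[N]^k\to\bits$ with the following properties.
\begin{enumerate}
\item $D$ has a public-coin NOF protocol of cost $321$. The protocol accepts every $1$-input with probability $1$, and every $0$-input with probability at most $4/15$.
\item Every deterministic or non-deterministic NOF protocol for $D$ has cost at least $\log_2(N)/2^{k+8}$.
\item A single deterministic algorithm, given $k$, $n$ and an input, evaluates $D$ in time polynomial in $n$.
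\end{enumerate}
\end{theorem}

Every function has a deterministic protocol of cost $n+1$, so for each fixed $k$ the separation is optimal up to constant factors. For $k=3$ it improves the exponent $1/2$ in the separation of \cite[Theorem 1.3]{KL25} to $1$. For growing $k$, the bound $\Omega(n/2^k)$ has the same order as the best lower bound we know of for any explicit function \cite{BNS92}. With private coins the protocol costs $O(\log n)$ bits. We therefore get explicit witnesses for the NOF class separations $\mathsf{coRP}\not\subseteq\mathsf{NP}$ and $\mathsf{P}\ne\mathsf{RP}$ for all $k\le(1-\eps)\log_2n$, where $\eps>0$ is any constant.

\paragraph{An identity testing perspective.}
The matrix that we lift tests a bilinear identity. In two-party communication, the use of such problems goes back to Chattopadhyay, Lovett, and Vinyals \cite{CLV19}. They showed that integer inner product is easy for randomized protocols and hard for deterministic protocols with an equality oracle. Cheung, Hatami, Hosseini, and Shirley \cite{CHHS23} used it to separate the factorization norm from randomized communication. Goh and Hatami \cite{GH26} recently reached constant randomized cost with a linear equality-oracle lower bound, using number fields of small discriminant. Our matrix can be viewed as a function field relative of theirs.

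Our randomized protocol is not new. It is the Merlin--Arthur protocol for inner product of Aaronson and Wigderson \cite{AW09}, in the form with algebraic geometry codes due to Rubinstein \cite{Rub18}, with Merlin's message fixed to zero. On the lower bound side, we use the Cauchy--Schwarz argument of Babai, Nisan, and Szegedy \cite{BNS92}. Composing a two-party problem with a multilinear gadget is also the approach of \cite{YZ25} in the one-way model. Rao and Yehudayoff \cite{RY15} had earlier used a discrepancy estimate to get a stronger bound for deterministic protocols than for randomized ones, in the case of disjointness. Our contributions are Theorem~\ref{thm:lift} and the observation that these tools combine to give the separation.

\paragraph{Covers and the Triangle Removal Lemma.}
Kelley and Lyu derive their lower bound from a covering theorem \cite[Theorem 4.1]{KL25}: a three-party cylinder intersection of density $\eps$ has a fractional cover of total weight $2^{-\Omega(\sqrt{\log(1/\eps)})}$ by large slice functions. They ask whether this extends to more players, possibly with \emph{generalized rectangles} in place of slices. These are the indicator functions $g(x_S)h(x_T)$, where $S,T$ partition $[k]$ into two nonempty parts. Our gadget shows that such an extension would be at least as strong as the triangle removal lemma.

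\begin{prop}\label{prop:cover}
Let $\eps,\delta,\eta>0$. Suppose that every cylinder intersection $F$ on a product of four finite sets with $\E[F]\le2\eps$ satisfies $F\le\sum_ic_iR_i$, for some $c_i\ge0$ and generalized rectangles $R_i$ with
$$
\E[R_i]\ge\eta\quad\text{for all }i,\qquad\sum_ic_i\E[R_i]\le\delta.
$$
Let $v\ge2$ be a power of two. Then every tripartite graph with parts of size $v$ and at most $\eps v^3$ triangles can be made triangle-free by deleting at most $3\delta v^2$ edges.
\end{prop}

By the construction of Ruzsa and Szemer\'edi \cite{RS78} with Behrend's sets \cite{Beh46}, this forces $\delta\ge2^{-O(\sqrt{\log(1/\eps)})}$ for $\eps\le1/2$. So the three-party parameters of \cite{KL25} are the best one could hope for with four players. Attaining them would prove the triangle removal lemma with Behrend-type bounds.

\paragraph{An Open Question for Three Players.}
Our function differs from the function $\1[\ip{x}{y}=\ip{x}{z}=\ip{y}{z}]$ studied in \cite{KLM24,KL25}. We do not improve the lower bound for that particular function, nor the three-party covering theorem. Section~\ref{sec:nof} explains why our argument cannot apply to it. Is its non-deterministic complexity also $\Omega(\log N)$?

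\section{Preliminaries}

Expectations are over independent uniform variables. For $u,v\in\F^m$ we write $\ip{u}{v}=\sum_iu_iv_i\in\F$, and $u*v$ for the coordinatewise product. We write $\Tr$ for the trace from a finite field of characteristic two to $\F_2$. Every $\F_2$-linear functional on $\K$ equals $t\mapsto\Tr(\lambda t)$ for a unique $\lambda\in\K$. Thus each $u\in\F_2^s$ determines an element $\lambda(u)\in\K$ with
\begin{equation}\label{eq:adjoint}
\ip{u}{\rho(t)}=\Tr(\lambda(u)\,t)\qquad\text{for all }t\in\K.
\end{equation}
Since $\rho$ is onto, $\lambda(u)\ne0$ whenever $u\ne0$.

We use one standard fact about protocols \cite[Chapter 6]{KN97}. If $D$ has a deterministic or non-deterministic NOF protocol of cost $c$, then $D$ is a union of at most $2^c$ cylinder intersections.

\subsection{Grid Norms and Cube Averages}

The $U(2,2)$ grid norm of a real matrix $w$ is defined by
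\begin{equation}\label{eq:grid}
\|w\|_{U(2,2)}^4:=\E_{a_0,a_1,b_0,b_1}\ \prod_{i,j\in\bits}w(a_i,b_j).
\end{equation}
The right-hand side equals $\E_{a_0,a_1}(\E_bw(a_0,b)w(a_1,b))^2$, so it is non-negative.

\begin{lemma}\label{lem:hadamard}
Let $\beta$ be a non-degenerate bilinear form on $\F_2^s$, and let $H(a,b)=(-1)^{\beta(a,b)}$. Then $\|H\|_{U(2,2)}=2^{-s/4}$.
\end{lemma}

\begin{proof}
The product in \eqref{eq:grid} is $(-1)^{\beta(a_0+a_1,b_0+b_1)}$. Its average over $b_0,b_1$ is $1$ if $a_0=a_1$, and $0$ otherwise.
\end{proof}

The next inequality is due to \cite{BNS92}; see also \cite{CT93,Raz00}. We include its proof.

\begin{lemma}\label{lem:cube}
Let $\Omega=X_1\times\cdots\times X_k$ and $W:\Omega\to\R$. For each $i$, let $f_i:\Omega\to[-1,1]$ be independent of the $i$-th coordinate. Then
$$
\big|\E[W\cdot f_1\cdots f_k]\big|^{2^k}\le\E\prod_{\omega\in\bits^k}W(x_{1,\omega_1},\dots,x_{k,\omega_k}),
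$$
where $x_{i,0},x_{i,1}$ are drawn from $X_i$.
\end{lemma}

\begin{proof}
For $0\le j\le k$, put $W_j=W\prod_{i>j}f_i$ and
$$
\Gamma_j=\E\prod_{\omega\in\bits^j}W_j(x_{1,\omega_1},\dots,x_{j,\omega_j},x_{j+1},\dots,x_k).
$$
Fix $j\ge1$, and let $\xi$ collect all variables of $\Gamma_{j-1}$ other than $x_j$. Since $W_{j-1}=f_jW_j$, we have $\Gamma_{j-1}=\E_\xi[A(\xi)\E_{x_j}G(\xi,x_j)]$. Here $A$ is the product of the copies of $f_j$, and $G$ is the product of the copies of $W_j$. As $|A|\le1$, Cauchy--Schwarz gives
$$
\Gamma_{j-1}^2\le\E_\xi\Big(\E_{x_j}G(\xi,x_j)\Big)^2=\Gamma_j.
$$
Hence $|\Gamma_0|^{2^k}\le\Gamma_k$, which is the claim.
\end{proof}

\subsection{Codes and Their Products}

For a rational place $P_\infty$ of a function field and an integer $u\ge0$, let $\mathcal L(uP_\infty)$ be the space of functions with a pole of order at most $u$ at $P_\infty$ and no other pole. If the genus is $g$, this space has dimension at least $u+1-g$. Each of its nonzero elements has at most $u$ zeros. Both facts can be found in \cite[Chapter 1]{Sti09}. We use the $e$-th level of the Garcia--Stichtenoth tower over $\F_{256}$.

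\begin{theorem}[\cite{GS96}; algorithm from \cite{SAKSD01}]\label{thm:gs}
For every integer $e\ge1$ there is a function field over $\F_{256}$ of genus at most $16^e$ with distinct rational places $P_\infty,P_1,\dots,P_L$, where $L=15\cdot16^e$. Given $e$ and $u<L$, a generator matrix of the code
$$
\{(f(P_1),\dots,f(P_L)):f\in\mathcal L(uP_\infty)\}
$$
can be computed deterministically in time polynomial in $L$.
\end{theorem}

\begin{lemma}\label{lem:code}
Let $m=16^e$ with $e\ge1$. There is a linear map $\Enc:\F_{256}^m\to\F_{256}^{15m}$, computable in time polynomial in $m$, such that
\begin{enumerate}
\item the first $m$ coordinates of $\Enc(u)$ are $u$, and
\item every nonzero vector in the span of the products $\Enc(u)*\Enc(v)$ has at most $4m$ zero coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\mathcal L(2mP_\infty)$ has dimension at least $m+1$. Evaluation at $P_1,\dots,P_{15m}$ is injective on it, because $2m<15m$. Put a generator matrix of the resulting code in reduced echelon form, keep $m$ of its rows, and move their pivot columns to the front. This defines $\Enc$ and gives the first property. A linear combination of products of codewords is the evaluation of a function in $\mathcal L(4mP_\infty)$, which gives the second.
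\end{proof}

\section{Lifted Matrices and Their Discrepancy}

This section outlines the whole argument and then proves Theorem~\ref{thm:lift}.

\subsection{Proof Overview}

\paragraph{Review of \cite{KLM24,KL25}.}
These works take a sparse pseudorandom set $D$ and show that a cylinder intersection covering a $2^{-t}$ fraction of $D$ is too large to fit inside $D$. To count the points of the cylinder intersection, they first pass to a subcube on which its faces are spread. In \cite{KL25} this step loses a factor $2^{O(t^2)}$, which accounts for the exponent $1/2$.

\paragraph{Our approach.}
We show instead that every cylinder intersection inside $D$ is much \emph{smaller} than $D$. Suppose that $W:\Omega\to\{\pm1\}$ equals $1$ on $D$, and that $|\E[FW]|\le\theta$ for every cylinder intersection $F$. If $F\subseteq D$, then $\E[F]=\E[FW]\le\theta$. So at least $\E[D]/\theta$ cylinder intersections are needed to write $D$ as a union. The function $W$ is hard for randomized protocols, but $D$ need not be.

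Here is an elementary three-player example. Let each of $x,y,z$ be a list of $32$ polynomials in $\F_2[t]$ of degree less than $m$. Let $D$ be the set of inputs on which $P=\sum_jx_jy_jz_j$ is the zero polynomial. The players can test this with $O(\log m)$ bits, by evaluating at a random point of an extension field with between $9m$ and $18m$ elements. For fixed $y,z$, membership in $D$ imposes fewer than $3m$ homogeneous linear equations on $x$, so $\E[D]\ge2^{-3m}$.

Now reduce modulo an irreducible polynomial of degree $m$. This identifies each input with a vector in $\F_{2^m}^{32}$, and $W=(-1)^{\Tr(P)}$ equals $1$ on $D$. The cube average of $W$ in Lemma~\ref{lem:cube} is $\Pr[y_jz_j=0\text{ for all }j]\le2^{-32(m-1)}$. We may therefore take $\theta=2^{-4(m-1)}$, and the non-deterministic complexity of $D$ is at least $m-4$. This is already linear in the input length.

Two changes lead to Theorem~\ref{thm:main}. Replacing polynomials by the codes of Lemma~\ref{lem:code} makes the field size constant, which removes the factor $\log m$ from the protocol. The protocol would still depend on $k$, because the number of summands must grow to offset the $2^k$-th root in Lemma~\ref{lem:cube}. To avoid this, we construct a two-party function and lift it. The gadget makes the $k$-dimensional cube average split into $2^{k-2}$ independent $2\times2$ grids, and this offsets the root at no cost in communication.

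\paragraph{Organization of the proof.}
Section~\ref{sec:indep} proves the independence statement, and Section~\ref{sec:liftproof} deduces Theorem~\ref{thm:lift}. The two-party function is built in Section~\ref{sec:matrix}. Section~\ref{sec:nof} combines the two.

\subsection{Independence Along a Cube}\label{sec:indep}

Put $T=2^{k-2}$. Given $\mathbf z=(z_{i,0},z_{i,1})_{1\le i\le k-2}\in\K^{2(k-2)}$ and $\omega\in\bits^{k-2}$, let $\pi_\omega=\prod_{i=1}^{k-2}z_{i,\omega_i}$. Define the $\F_2$-linear map
$$
\Psi_{\mathbf z}:\K\to(\F_2^s)^T,\qquad\Psi_{\mathbf z}(x)=\big(\rho(x\pi_\omega)\big)_{\omega\in\bits^{k-2}}.
$$

\begin{lemma}\label{lem:onto}
If $n\ge2^ks$, then $\Pr_{\mathbf z}[\Psi_{\mathbf z}\text{ is not onto}]\le2^{-2sT}$.
\end{lemma}

\begin{proof}
If $\Psi_{\mathbf z}$ is not onto, some nonzero $(u_\omega)_\omega\in(\F_2^s)^T$ is orthogonal to its image. By \eqref{eq:adjoint}, this says that $\Tr\big(x\sum_\omega\lambda(u_\omega)\pi_\omega\big)=0$ for all $x\in\K$. Equivalently,
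\begin{equation}\label{eq:relation}
\sum_{\omega\in\bits^{k-2}}\lambda(u_\omega)\prod_{i=1}^{k-2}z_{i,\omega_i}=0.
\end{equation}
Fix a nonzero tuple $(u_\omega)_\omega$. Some coefficient $\lambda(u_\omega)$ is nonzero, and different $\omega$ give different monomials. So the left-hand side of \eqref{eq:relation} is a nonzero polynomial in $\mathbf z$ of degree $k-2$. By the Schwartz--Zippel lemma, it vanishes with probability at most $(k-2)2^{-n}$.

There are fewer than $2^{sT}$ nonzero tuples. Since $k-2\le2^{sT}$ and $n\ge4sT$, a union bound gives probability at most $2^{2sT-n}\le2^{-2sT}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lift}}\label{sec:liftproof}

Apply Lemma~\ref{lem:cube} to $w\up$, writing $x_0,x_1$ and $y_0,y_1$ for the two copies of the first two inputs. We obtain
$$
\big|\E[F\cdot w\up]\big|^{4T}\le\E_{\mathbf z}\Bigg[\ \E_{x_0,x_1,y_0,y_1}\ \prod_{\omega\in\bits^{k-2}}\ \prod_{i,j\in\bits}w\big(\rho(x_i\pi_\omega),\rho(y_j\pi_\omega)\big)\Bigg].
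$$
Suppose first that $\Psi_{\mathbf z}$ is onto. Then $\Psi_{\mathbf z}(x_0),\Psi_{\mathbf z}(x_1),\Psi_{\mathbf z}(y_0),\Psi_{\mathbf z}(y_1)$ are independent and uniform in $(\F_2^s)^T$. In other words, the $4T$ vectors $\rho(x_i\pi_\omega)$ and $\rho(y_j\pi_\omega)$ are independent and uniform in $\F_2^s$. The inner expectation therefore factors over $\omega$, and each of the $T$ factors equals $\|w\|_{U(2,2)}^4$.

For all other $\mathbf z$, the inner expectation is at most $1$, because $|w|\le1$. By Lemma~\ref{lem:onto},
$$
\big|\E[F\cdot w\up]\big|^{4T}\le\|w\|_{U(2,2)}^{4T}+2^{-2sT}\le\big(\|w\|_{U(2,2)}+2^{-s/2}\big)^{4T}.
$$
Taking roots proves the theorem.\qed

\section{A Testable Set of Orthogonal Pairs}\label{sec:matrix}

We now construct the matrix to be lifted. It must have density well above $2^{-s/4}$, the grid norm in Lemma~\ref{lem:hadamard}.

\begin{prop}\label{prop:matrix}
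Let $m=16^e$ with $e\ge1$, and let $s=320m$. There are a function $M:\F_2^s\times\F_2^s\to\bits$, computable in time polynomial in $s$, and a non-degenerate bilinear form $\beta$ on $\F_2^s$ such that
\begin{enumerate}
\item $M(a,b)=1$ implies $\beta(a,b)=0$;
\item $M(0,0)=1$ and $\E[M]\ge2^{-s/8}$;
\item $M$ has a two-party public-coin protocol of cost $321$ that always accepts $1$-inputs and accepts each $0$-input with probability at most $4/15$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a basis of $\F_{256}$ over $\F_2$ and use it to identify $\F_2^s$ with $(\F_{256}^m)^{40}$. Write $a=(a_1,\dots,a_{40})$ and $b=(b_1,\dots,b_{40})$. With $\Enc$ as in Lemma~\ref{lem:code}, define
$$
B(a,b)=\sum_{j=1}^{40}\Enc(a_j)*\Enc(b_j)\in\F_{256}^{15m},
$$
and put
$$
M(a,b)=\1[B(a,b)=0],\qquad\beta(a,b)=\Tr\Big(\sum_{j=1}^{40}\ip{a_j}{b_j}\Big).
$$
The function $M$ is computable in polynomial time. The form $\beta$ is non-degenerate: if $a\ne0$, then $b\mapsto\sum_j\ip{a_j}{b_j}$ takes every value in $\F_{256}$, including values of trace $1$.

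\emph{Orthogonality.} By the first property of $\Enc$, the sum of the first $m$ coordinates of $B(a,b)$ is $\sum_j\ip{a_j}{b_j}$. So $B(a,b)=0$ implies $\beta(a,b)=0$.

\emph{Density.} Clearly $B(0,0)=0$. By the second property of $\Enc$, the vector $B(a,b)$ is zero as soon as its first $4m+1$ coordinates are zero. For fixed $a$, this is a system of $4m+1\le5m$ homogeneous linear equations in $b$ over $\F_{256}$. Hence $\E[M]\ge256^{-5m}=2^{-s/8}$.

\emph{Protocol.} The public coins select a uniform coordinate $i\in[15m]$. The player holding $a$ sends the $40$ field elements $\Enc(a_j)_i$, which takes $320$ bits. The player holding $b$ computes $B(a,b)_i$ and sends one bit, accepting exactly when this value is zero. If $B(a,b)=0$, the protocol always accepts. Otherwise at most $4m$ of the $15m$ coordinates lead to acceptance.
\end{proof}

\section{Number-on-Forehead Communication Lower Bound}\label{sec:nof}

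\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m$ be the largest power of $16$ with $320m\le n/2^k$, and put $s=320m$. Since $n/2^k\ge2^{13}>320\cdot16$, we have $m\ge16$. By the maximality of $m$,
$$
n/2^{k+4}<s\le n/2^k.
$$
Take $M$ and $\beta$ from Proposition~\ref{prop:matrix}. Identify $[N]$ with $\K=\F_{2^n}$, and define
$$
D:=M\up,\qquad W:=H\up,\qquad\text{where }H=(-1)^{\beta}.
$$
Below we write $\pi=z_1\cdots z_{k-2}$, with $\pi=1$ if $k=2$.

\emph{Explicitness.} An irreducible polynomial of degree $n$ over $\F_2$ can be found deterministically in time polynomial in $n$ \cite{Sho90}. It provides a basis of $\K$ and efficient arithmetic. So $\rho(x\pi)$, $\rho(y\pi)$ and $D$ can be computed in polynomial time.

\emph{Upper bound.} Player 2 sees $x$ and all the $z_i$, and so knows $a=\rho(x\pi)$. Likewise player 1 knows $b=\rho(y\pi)$. These two players run the protocol for $M(a,b)$, and the others stay silent. With private coins, player 2 chooses and announces the coordinate $i\in[15m]$, at an extra cost of $O(\log n)$ bits.

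\emph{Lower bound.} Fix $z_1,\dots,z_{k-2}$. If $\pi\ne0$, then $(a,b)$ is uniform in $\F_2^s\times\F_2^s$ for uniform $x,y$. If $\pi=0$, then $D=M(0,0)=1$. Thus
\begin{equation}\label{eq:dense}
\E[D]\ge\E[M]\ge2^{-s/8}.
\end{equation}
Let $F\subseteq D$ be a cylinder intersection. By the first item of Proposition~\ref{prop:matrix}, $W=1$ on $D$. Theorem~\ref{thm:lift} and Lemma~\ref{lem:hadamard} now give
\begin{equation}\label{eq:small}
\E[F]=\E[F\cdot W]\le2^{-s/4}+2^{-s/2}\le2^{1-s/4}.
\end{equation}
A deterministic or non-deterministic protocol of cost $c$ writes $D$ as a union of at most $2^c$ such sets $F$. Comparing \eqref{eq:dense} with \eqref{eq:small}, we conclude that
$$
c\ge\frac s8-1\ge\frac n{2^{k+7}}-1\ge\frac n{2^{k+8}}.\qedhere
$$
\end{proof}

\paragraph{Signed sums, and the function of \cite{KLM24}.}
The argument also rules out short signed representations. If $D=\sum_ic_iF_i$ with real coefficients $c_i$ and cylinder intersections $F_i$, then
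$$
2^{-s/8}\le\E[D]=\E[D\cdot W]\le2^{1-s/4}\sum_i|c_i|,
$$
so $\sum_i|c_i|\ge2^{s/8-1}$. This is why the method cannot apply to the function of \cite{KLM24}. For independent uniformly random functions $\sigma,\tau:\F_q\to\{\pm1\}$ and any $a,b,c\in\F_q$,
$$
\1[a=b=c]=\E_{\sigma,\tau}\big[\sigma(a)\cdot\sigma(b)\tau(b)\cdot\tau(c)\big].
$$
When $a,b,c$ are the three inner products $\ip xy,\ip xz,\ip yz$, the expression inside the expectation is a signed sum of eight cylinder intersections. So that function has a representation with $\sum_i|c_i|\le8$.

\section{Covers for Four Players}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Write $v=2^s$ and identify each part of the graph with $V=\F_2^s$. Let $\Delta:V^3\to\bits$ indicate the triangles. Let $\mathcal T\subseteq V^3$ be a maximal family of edge-disjoint triangles, of size $\gamma v^2$. Deleting the edges of these triangles leaves no triangle, so it suffices to prove $\gamma\le\delta$. We may assume $\gamma>0$.

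Put $p=(v/\gamma)\1_{\mathcal T}$. Then $\E[p]=1$. By edge-disjointness, the average of $p$ over any one coordinate, with the other two fixed, is at most $1/\gamma$.

Let $n$ be large, and take $\K$ and $\rho$ as in Definition~\ref{def:lift}. For $\phi:V^3\to\R$, define a function on $\K^4$ by
$$
\phi^\circ(x_1,x_2,x_3,z)=\phi\big(\rho(x_1z),\rho(x_2z),\rho(x_3z)\big).
$$
Then $F=\Delta^\circ$ is a cylinder intersection, since each of the three edge conditions omits one of the $x_i$. For each $z\ne0$ the three arguments are independent and uniform. Therefore $\E[F]\le\eps+2^{-n}\le2\eps$ and $\E[p^\circ]\ge1-2^{-n}$.

We claim that every generalized rectangle $R$ satisfies
\begin{equation}\label{eq:evasive}
\E[R\cdot p^\circ]\le\frac{\E[R]+v2^{-n/4}}{\gamma}.
\end{equation}
The partition defining $R$ separates $z$ from some $x_i$, and by symmetry we may assume $i=3$. Expand $p$ in its third coordinate:
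$$
p(a,b,c)=\sum_{u\in V}p_u(a,b)(-1)^{\ip uc},\qquad|p_u(a,b)|\le\E_c\,p(a,b,c)\le1/\gamma.
$$
The term $u=0$ contributes at most $\E[R]/\gamma$ to $\E[R\cdot p^\circ]$. For $u\ne0$, fix $x_1$ and $x_2$. By \eqref{eq:adjoint}, the contribution of $u$ then has the form
$$
\frac1\gamma\E_{x_3,z}\Big[g(z)\,h(x_3)\,(-1)^{\Tr(\lambda(u)x_3z)}\Big]
$$
with $|g|,|h|\le1$. The bilinear form $\Tr(\lambda(u)x_3z)$ on $\K$ is non-degenerate. So Lemma~\ref{lem:cube} with $k=2$ and Lemma~\ref{lem:hadamard} bound this by $2^{-n/4}/\gamma$ in absolute value. Averaging over $x_1,x_2$ and summing over $u$ proves \eqref{eq:evasive}.

Now take the cover $F\le\sum_ic_iR_i$ given by the hypothesis. The function $p^\circ$ is non-negative and supported on $F$, and $\E[R_i]\ge\eta$ for all $i$. Hence
$$
1-2^{-n}\le\E[F\cdot p^\circ]\le\sum_ic_i\E[R_i\cdot p^\circ]\le\Big(1+\frac{v2^{-n/4}}{\eta}\Big)\frac\delta\gamma.
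$$
Letting $n\to\infty$ gives $\gamma\le\delta$.
\end{proof}

\end{document}
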